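\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\WW}{{\mathcal W}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Li}{Li}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}

\title[Holomorphic $q$-expansions on $\SL(3)$]
{Holomorphic $q$-expansions of cusp forms on $\SL(3)$ and elliptic $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

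\begin{document}
\begin{abstract}
We attach holomorphic power series in two variables to every cusp form on
$\GL(3)$ over $\Q$ whose archimedean component is induced from a discrete
series, or a limit of discrete series, of $\GL(2,\R)$. This includes all
cohomological cusp forms, at every level. The series that arise are exactly
those that have no poles at roots of unity and obey an explicit three-term
relation. It is the cuspidal counterpart of the relation found by Felder and
Varchenko for sums of even powers of divisors. We also give solutions with
poles, which are two-parameter deformations of $L$-values of classical cusp
forms.
\end{abstract}
\maketitle

\section{Introduction}
Let $f(\tau)=\sum_{n\geq1}a(n)q^n$, $q=e^{2\pi i\tau}$, be a power series whose
coefficients grow polynomially. One identity between holomorphic functions on
the upper half-plane $H$, namely $f(-1/\tau)=\tau^kf(\tau)$, decides whether
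$f$ is a cusp form of weight $k$ for $\SL(2,\Z)$. For $\SL(3,\Z)$ the symmetric
space has dimension five, and the Fourier coefficients $A(m,n)$ of a cusp form
multiply non-holomorphic Whittaker functions.

Felder and Varchenko discovered that there are nevertheless holomorphic
$q$-series with an $\SL(3,\Z)$ symmetry. For odd $k\geq5$, their elliptic zeta
values \cite{FV2} are
\[
Z_k(\tau,\sigma)=D_k(q)+D_k(r)+2\sum_{(s,t)=1}D_k(q^sr^t),
\qquad r=e^{2\pi i\sigma}.
\]
Here $D_k$ is a multiple of $\sum_n\sigma_{k-1}(n)q^n$, and $(s,t)$ runs, as
always below, over pairs of coprime positive integers. The symmetry is a
three-term relation: the sum of $x_3^{-k}Z_k(x_2/x_3,-x_1/x_3)$ over the cyclic
permutations of $x_1,x_2,x_3$ vanishes. Like the elliptic gamma function
\cite{FV1}, these functions are automorphic forms of degree one, that is,
$1$-cocycles. They are of Eisenstein type. In this paper we find the cusp forms
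of the theory.

We first describe the result for level one and integer weight $k\geq1$. Given
numbers $A(m,n)$ of polynomial growth, set
\[
F(\tau,\sigma)=\sum_{m,n=1}^\infty (mn)^{k-1}A(m,n)\,q^mr^n
\]
and, choosing integers $s',t'$ with $s't-t's=1$,
\begin{equation}\label{e-Zintro}
Z(x,\xi)=\sum_{(s,t)=1}\left(
\frac{F\bigl(\frac{sx_2-tx_1}{x_3},
 \frac{s'\xi_1+t'\xi_2}{s\xi_1+t\xi_2}\bigr)}{x_3^k\,(s\xi_1+t\xi_2)^k}
-\frac{F\bigl(\frac{s'x_1+t'x_2}{sx_1+tx_2},
 \frac{s\xi_2-t\xi_1}{\xi_3}\bigr)}{(sx_1+tx_2)^k\,\xi_3^k}\right).
\end{equation}
The variables satisfy $\sum\xi_ix_i=0$, and $x_i/x_{i+1},\ \xi_i/\xi_{i+1}\in H$
for $i\in\Z/3\Z$. We prove that the $A(m,n)$ are the coefficients of a cusp
form for $\SL(3,\Z)$, with archimedean component induced from the (limit of)
discrete series of weight $2k-1$, if and only if two conditions hold. First,
{\em the sum of $Z$ over the three cyclic permutations of the indices is zero}.
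Second, the coefficient of each $r^n$ in $F$ stays bounded as $q$ tends radially
to a root of unity, and likewise with $q$ and $r$ exchanged. For example, the
symmetric square \cite{GJ} of the discriminant $\Delta$ gives the solution
\[
F=qr-1472(q^2r+qr^2)-113643(q^3r+qr^3)-2027520\,q^2r^2+\cdots
\]
of weight $k=12$.

The general statement, Theorem \ref{t-main}, allows any congruence subgroup and
complex weights. It covers every cuspidal representation of $\GL(3)$ over $\Q$
whose archimedean component is not a principal series. Among these are all
cohomological ones and, already at level one, infinitely many that are not
self-dual \cite{Bu}. It also covers the archimedean type of three-dimensional
Artin representations in which complex conjugation is not a scalar. It does not
cover spherical Maass forms.

Automorphy on $\GL(3)$ has been characterized by the functional equations of
twisted $L$-functions \cite{JPS}, and by invariant distributions and Voronoi
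summation formulae \cite{MS}. For $\SL(2,\Z)$, Lewis and Zagier \cite{LZ} encode
Maass forms by holomorphic $q$-series subject to a condition of analytic
continuation. We know of no earlier characterization of cusp forms on $\GL(3)$
by an identity between holomorphic $q$-series.

Our proof uses the cohomology in degree one of the open $\SL(3,\R)$-orbit in
the complex flag manifold. The idea of giving Fourier coefficients to such
classes is due to Carayol \cite{Ca}, who treats $\mathrm U(2,1)$. Our open cover
is modelled on the one used in \cite{FHRZ} for the elliptic gamma function. The
use of the Euclidean algorithm in Section \ref{s-direct} follows
\cite[Proposition 2.1]{FV2}, and the reduction to unimodular triangles in
Section \ref{s-cocycle} is the one familiar from modular symbols \cite{AR}.

\section{The three-term relation}\label{s-statement}
Let $G=\SL(3,\R)$, $K=\mathrm{SO}(3)$, and let $U\subset G$ be the group of
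unipotent upper triangular matrices. Write $e(t)=e^{2\pi it}$. We fix an integer
$d\geq1$ and complex numbers $k,l$ with
\[
k+l=d+1,\qquad \re k=\re l=w:=(d+1)/2 .
\]
Let $\pi=\pi_{k,l}$ be the representation of $G$ unitarily induced from the
representation $\mathcal D_d\otimes|\det|^{(l-k)/2}$ of the Levi subgroup
$\GL(2,\R)$. Here $\mathcal D_d$ is the discrete series of lowest weight $d$, or
the limit of discrete series if $d=1$. The representation $\pi$ is irreducible
and generic, and we fix a Whittaker model $v\mapsto\WW_v$ of it.

Let $\Gamma\subset\SL(3,\Z)$ be a subgroup containing the principal congruence
subgroup $\Gamma(N)$. An {\em automorphic form} (a {\em cusp form}) {\em of type
$\pi$} is a homomorphism $\phi:v\mapsto\phi_v$ from the Harish-Chandra module of
$\pi$ to the automorphic forms (cusp forms) on $\Gamma\backslash G$. By
uniqueness of Whittaker models \cite{Sha}, it has Fourier coefficients
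$A_\gamma(m,n)$, for $\gamma\in\SL(3,\Z)$ and $m,n\in N^{-1}\Z_{>0}$, defined by
\begin{equation}\label{e-A}
\int_{(U\cap\Gamma(N))\backslash U}\phi_v(\gamma ug)\,e(-mu_{23}-nu_{12})\,du
=\frac{A_\gamma(m,n)}{mn}\,\WW_v(t_{m,n}g).
\end{equation}
The measure has mass one, and $t_{m,n}=(m^2n)^{-1/3}\diag(mn,m,1)$.

We turn to the holomorphic side. The group $G$ acts on pairs consisting of a
column $x\in\C^3$ and a row $\xi\in\C^3$ by $g(x,\xi)=(gx,\xi g^{-1})$. Let
\[
\tilde D=\{(x,\xi):\ \xi x=0,\ \re(\xi\bar x)<0\},
\]
and let $D$ be the image of $\tilde D$ in the flag manifold. Holomorphic
functions on $\tilde D$ that are homogeneous of degree $-k$ in $x$ and $-l$ in
$\xi$, in the sense of Euler's equations, are the sections of a $G$-equivariant
line bundle $\LL$ on $D$. We regard the cross product of two columns as a row
and vice versa, and define the real row $\eta$ and the real column $o$ by
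\[
\eta=\frac{x\times\bar x}{2i},\qquad o=\frac{\xi\times\bar\xi}{2i}.
\qquad\text{Then}\quad \eta o=\tfrac14|\xi\bar x|^2>0 .
\]

A {\em cusp} is a pair $\ff=(a,\alpha)$ of a primitive integer column and a
primitive integer row with $\alpha a=0$. The cusps form the $\SL(3,\Z)$-orbit of
$\ff_0=(e_1,e_3^*)$. Set
\[
W_\ff=\{\eta a>0,\ \alpha o>0\}\subset D,\qquad
j_\ff=(\alpha x)^{-k-l}\,(\xi a/\alpha x)^{-l}.
\]
On $W_{\ff_0}$ we use the coordinates
\begin{equation}\label{e-coord}
x=x_3\,(z,\tau,1)^T,\qquad \xi=\xi_1\,(1,-\sigma,\sigma'),\qquad
\sigma'=\sigma\tau-z .
\end{equation}
We have $\eta_1=|x_3|^2\im\tau$, $o_3=|\xi_1|^2\im\sigma$ and
$-\xi\bar x=\xi_1\bar x_3\kappa$, where
\begin{equation}\label{e-kappa}
\kappa=2i(\im z-\sigma\im\tau)=2i(\bar\tau\im\sigma-\im\sigma'),
\qquad \re\kappa=2\im\tau\im\sigma .
\end{equation}
Thus $(\tau,\sigma,z)$ identifies $W_{\ff_0}$ with $H\times H\times\C$. Moreover
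$\xi_1/x_3$ is never a negative real number. So we may use the principal branch
in $j_\ff$, which becomes a nowhere vanishing section of $\LL$ on $W_\ff$.

A {\em system of $q$-series} for $\Gamma$ is a family of sections $F_\ff$ of
$\LL$ on the sets $W_\ff$, such that $F_{\gamma\ff}(\gamma p)=F_\ff(p)$ for
$\gamma\in\Gamma$, and
\[
F_{\gamma\ff_0}(\gamma p)=j_{\ff_0}(p)\sum_{m,n\in N^{-1}\Z_{>0}}
B_\gamma(m,n)\,e(m\tau+n\sigma),\qquad \gamma\in\SL(3,\Z),
\]
with coefficients of polynomial growth. For $\Gamma=\SL(3,\Z)$ this is a single
power series in $q$ and $r$. The system {\em has no poles} if each of the series
$\sum_mB_\gamma(m,n)e(m\tau)$ and $\sum_nB_\gamma(m,n)e(n\sigma)$ stays bounded
as its variable tends vertically to any rational number.

For all large $M_1,M_2$, the double series is
$O((\im\tau)^{-M_1}(\im\sigma)^{-M_2})$. Hence
\begin{equation}\label{e-bound}
|F_{a,\alpha}|\ll |\alpha x|^{2M_1-\re k}\,|\xi a|^{2M_2-\re l}\,
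(\eta a)^{-M_1}(\alpha o)^{-M_2},
\end{equation}
uniformly in the cusp. Taking $M_2$ large compared with $M_1$, we see that
$\sum_\alpha F_{a,\alpha}$ converges normally when $\alpha$ runs over a closed
cone on which $\alpha o>0$. The same holds for sums over $a$.

Let $a_1,a_2,a_3$ be a basis of $\Z^3$ of determinant one, with dual basis
$\alpha_1,\alpha_2,\alpha_3$. On the open set where all $\eta a_i$ and
$\alpha_io$ are positive, put
\[
Z(a_1,a_2,a_3)=\sum_{(s,t)=1}
\bigl(F_{sa_1+ta_2,\,\alpha_3}-F_{a_3,\,s\alpha_1+t\alpha_2}\bigr).
\]
The system obeys the {\em three-term relation} if, for every such basis,
\begin{equation}\label{e-three}
Z(a_1,a_2,a_3)+Z(a_2,a_3,a_1)+Z(a_3,a_1,a_2)=0 .
\end{equation}
Modulo $\Gamma$ these are finitely many identities. For $\Gamma=\SL(3,\Z)$ there
is only one, and if $k=l$ then $Z(e_1,e_2,e_3)$ is the function
\eqref{e-Zintro}.

\begin{thm}\label{t-main}
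Let $F$ be a system of $q$-series for $\Gamma$. The following conditions on $F$
are equivalent.
\begin{enumerate}
\item[(i)] There is a cusp form $\phi$ of type $\pi_{k,l}$ for $\Gamma$ with
\begin{equation}\label{e-AB}
B_\gamma(m,n)=m^{(2k+l)/3-1}\,n^{(k+2l)/3-1}A_\gamma(m,n).
\end{equation}
\item[(ii)] $F$ obeys the three-term relation and has no poles.
\end{enumerate}
Formula \eqref{e-AB} is a linear bijection between all cusp forms of type
$\pi_{k,l}$ for $\Gamma$ and all systems satisfying {\rm(ii)}.
\end{thm}

The proof occupies Sections \ref{s-cocycle}--\ref{s-converse}. If $k=l\geq2$ is
an integer, let $E_k$ be the finite-dimensional representation of highest weight
$(k-2,0,2-k)$. Then $\pi_{k,k}$ is the only generic unitary representation with
relative Lie algebra cohomology in $E_k$, and this cohomology has dimension one
in degree two \cite[Lemme 3.14]{Cl}. We obtain:

\begin{corollary}
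For integers $k=l\geq2$, the space of systems for $\Gamma$ that obey
\eqref{e-three} and have no poles is isomorphic to
$H^2_{\mathrm{cusp}}(\Gamma,E_k)$.
\end{corollary}

\section{Sums along paths of cusps}\label{s-cocycle}
Fix a system $F$. A cusp $\ff$ is {\em positive} at $p\in D$ if $p\in W_\ff$. Two
cusps are {\em adjacent} if they have the same column or the same row.

Positive cusps exist, and any two of them, $(a,\alpha)$ and $(a',\alpha')$, are
joined by a path of adjacent positive cusps. Indeed, neither $a$ nor $a'$ is
proportional to $o$, so there is a primitive $b$ with $\eta b>0$,
$\det(a,b,o)\neq0$ and $\det(a',b,o)\neq0$. Let $\beta,\beta'$ be the primitive
rows that are positive on $o$ and vanish on $a,b$ and on $a',b$, respectively.
The path passes through $(a,\beta)$, $(b,\beta)$, $(b,\beta')$, $(a',\beta')$.
This argument uses only that $\eta$ and $o$ are non-zero.

Let $\ff=(a,\alpha)$ and $\fg$ be adjacent positive cusps. We write $\ff<\fg$ if
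\[
\fg=(b,\alpha),\ \ a\times b\in\R_{>0}\,\alpha,\qquad\text{or}\qquad
\fg=(a,\beta),\ \ \beta\times\alpha\in\R_{>0}\,a .
\]
The cusps {\em between} $\ff$ and $\fg$ are the $(c,\alpha)$ with $c$ in the open
cone spanned by $a,b$, or the $(a,\beta')$ with $\beta'$ in the open cone spanned
by $\alpha,\beta$. Set $\Psi(\ff,\ff)=0$ and, for $\ff<\fg$,
\[
\Psi(\ff,\fg)=-\Psi(\fg,\ff)=\tfrac12F_\ff+\tfrac12F_\fg
+\sum_{\fh\ \mathrm{between}\ \ff,\,\fg}F_\fh .
\]
The positive cusps with a given column, or with a given row, are totally ordered
by $<$, and among them $\Psi(\ff,\fg)+\Psi(\fg,\fh)=\Psi(\ff,\fh)$. The left-hand
side of \eqref{e-three} is the sum of $\Psi$ around the hexagon
\[
(a_1,\alpha_3),\ (a_2,\alpha_3),\ (a_2,\alpha_1),\ (a_3,\alpha_1),\
(a_3,\alpha_2),\ (a_1,\alpha_2),
\]
because the terms with weight $\frac12$ cancel.

\begin{proposition}\label{p-paths}
If $F$ obeys the three-term relation, then for every $p\in D$ the sum of $\Psi$
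along every closed path of cusps positive at $p$ vanishes at $p$.
\end{proposition}

\noindent{\it Proof:}
By continuity we may assume that $o$ lies in no rational plane. For each
primitive $a$ with $\eta a>0$, choose a positive cusp $(a,\alpha_a)$. For two such
vectors $a\neq b$, let $\Theta(a,b)$ be the sum of $\Psi$ along
$(a,\alpha_a),(a,\beta),(b,\beta),(b,\alpha_b)$, where $\beta a=\beta b=0$ and
$\beta o>0$. Put $\Theta(a,a)=0$ and
\[
T(a,b,c)=\Theta(a,b)+\Theta(b,c)+\Theta(c,a).
\]
The sum along a closed path is a sum of values of $T$, so we must show that $T=0$.
The function $T$ is alternating, it vanishes if $\det(a,b,c)=0$, and
\begin{equation}\label{e-T}
T(a,b,c)=T(a',b,c)+T(a,a',c)+T(a,b,a').
\end{equation}
If $|\det(a,b,c)|>1$, there is a primitive vector $a'=t_1a+t_2b+t_3c$ with
$0\leq t_i<1$. Then $\eta a'>0$, and the three determinants on the right of
\eqref{e-T} are smaller. So we may assume that $a,b,c$ is a basis of $\Z^3$.

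Write $o=o_aa+o_bb+o_cc$. We use induction on the number of negative
coordinates. If there are none, $T(a,b,c)=0$ by \eqref{e-three}. Otherwise, since
$\eta o>0$, we may assume that $o_a>0>o_b$. Let $\Omega\subset D$ be the open set
where $\eta a,\eta b,\eta c>0$ and $o_a,o_b,o_c$ have the given signs. On $\Omega$,
the function $T(a,b,c)$ is the sum of $\Psi$ around a fixed hexagon, so it is
holomorphic.

The set $\Omega$ is connected. Indeed $D$ is a bundle with fibre $H$ over the
pairs of rays $(\eta,o)$ with $\eta o>0$, and the conditions on $(\eta,o)$ are
convex in the six variables $\eta a,\eta b,\eta c,o_a\eta a,o_b\eta b,o_c\eta c$.
It is thus enough to treat the non-empty open subset where $\eta a>\eta b$ and
$o_a+o_b>0$. There we apply \eqref{e-T} with $a'=a-b$. The last term is zero. The
other two vanish by induction, since
\[
o=o_aa'+(o_a+o_b)b+o_cc=(o_a+o_b)a-o_ba'+o_cc .
\]
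\hfill$\square$
\medskip

Thus, if $F$ obeys the three-term relation, summation along paths defines a
holomorphic section $\Psi(\ff,\fg)$ on $W_\ff\cap W_\fg$ for any two cusps. These
sections form a $\Gamma$-equivariant \v Cech cocycle. We denote its class by
\[
[F]\in H^1(D,\LL)^\Gamma .
\]

\noindent{\bf Remark.} The functions $\psi_\gamma=\Psi(\ff_0,\gamma\ff_0)$,
$\gamma\in\Gamma$, satisfy
$\psi_{\gamma\gamma'}(p)=\psi_\gamma(p)+\psi_{\gamma'}(\gamma^{-1}p)$ on their
common domain. This is the cocycle property considered in \cite{FV1,FV2}.

\section{Cohomology of the open orbit}\label{s-orbit}
Let $x^0=(1,i,0)^T/\sqrt2$ and $\xi^0=-(x^0)^T$. The map $g\mapsto g(x^0,\xi^0)$
identifies $G$ with the subset $\{\xi\bar x=-1\}$ of $\tilde D$, and we use this
identification from now on. The fibres of $G\to D$ are the sets
$\{(\lambda x,\bar\lambda^{-1}\xi):\lambda\in\C^\times\}$. The absolute value of a
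section of $\LL$ is constant on them, which gives a $G$-invariant norm $\|\cdot\|$
on $\LL$. For real $a,\alpha$ and $g=(x,\xi)$ we have
\begin{equation}\label{e-norms}
|g^{-1}a|^2=2|\xi a|^2+4(\eta a)^2,\qquad
|\alpha g|^2=2|\alpha x|^2+4(\alpha o)^2,
\end{equation}
as one checks at $g=1$. The image of $K$ in $D$ is a conic $C$, on which $\LL$ has
degree $-2(d+1)$. Its translates cover $D$, so $H^0(D,\LL)=0$.

Let $V=H^1(D,\LL)$, with the topology coming from smooth Dolbeault forms, and let
$V'$ be its continuous dual. We need the following known facts.

\begin{thm}\label{t-known}\
\begin{enumerate}
\item[(i)] {\rm(\cite{SW,Wo}; \cite[Chapters VIII and XI]{KV})} The space $V$ is a
Fr\'echet $G$-module. It is the maximal globalization of the contragredient of
$\pi$.
\item[(ii)] {\rm(\cite{Sch,KS})} The dual $V'$ is the space of analytic vectors of
$\pi$. The formula $\phi_v(g)=v(g^{-1}\phi)$ identifies elements $\phi\in V$ with
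homomorphisms from the Harish-Chandra module of $\pi$ to $C^\infty(G)$.
\end{enumerate}
\end{thm}

In (i), the module is cohomologically induced from the Cartan subgroup
$\C^\times$, in the weakly good range. Its lowest $K$-type is $H^1(C,\LL)$, of
dimension $2d+1$. The infinitesimal character of its dual satisfies
$\lambda_1-\lambda_2=1-k$ and $\lambda_2-\lambda_3=1-l$.

By (ii), automorphic forms of type $\pi$ are the classes $\phi\in V^\Gamma$ for
which the functions $\phi_v$ have moderate growth. By the Casselman--Wallach
theorem \cite[Chapter 11]{Wa}, such a $\phi$ extends continuously to smooth
vectors. So \eqref{e-A} holds for all $v\in V'$. If $\phi$ is cuspidal, each
$\phi_v$ is rapidly decreasing: for fixed non-zero rational $a,\alpha$ and all
$M$,
\begin{equation}\label{e-rapid}
\phi_v(g)\ll\min(1,|g^{-1}a|,|\alpha g|)^M .
\end{equation}

A class $\phi\in V$ defines a holomorphic $\LL$-torsor $\TT$ on $D$. Differences of
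local holomorphic sections of $\TT$ form a \v Cech cocycle for $\phi$, and
$\bar\partial$ of a global smooth section is a Dolbeault form for $\phi$. Since
$H^0(D,\LL)=0$, the torsor has no non-trivial automorphisms. Hence $\Gamma$ acts
on $\TT$ if $\phi\in V^\Gamma$.

Over the conic $gC$, the torsor has a unique smooth section whose $\bar\partial$ is
harmonic for the $gKg^{-1}$-invariant metrics. Let $S(g)$ be its value at the
image of $g$ in $D$. This defines a smooth map $S:G\to\TT$ over $D$, which is
$\Gamma$-equivariant if $\phi\in V^\Gamma$.

Let $\mathfrak b\subset\mathfrak{sl}(3,\C)$ be the isotropy algebra of the base
point of $D$. Its elements, viewed as left-invariant vector fields on $G$, kill
holomorphic functions on $D$. Locally write $S=h+\psi f$, where $h$ and $f$ are
holomorphic sections of $\TT$ and $\LL$, and $\psi$ is a function on $G$. For
$X\in\mathfrak b$, the function $\nabla_XS=(X\psi)f$ on $G$ does not depend on
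these choices.

The number $v_X(\phi)=\nabla_XS(1)$ is obtained from a Dolbeault form for $\phi$
by differentiation and by the Green operator of $C$. So it is a continuous linear
function of $\phi$. Since the construction commutes with $G$,
\begin{equation}\label{e-nabla}
\nabla_XS=\phi_{v_X},\qquad v_X\in V'.
\end{equation}
Thus the functions $\phi_{v_X}$ give the derivatives of $S$ along the fibres of
$G\to D$. They also give $\bar\partial(S\circ\iota)$ for any smooth local section
$\iota$ of $G\to D$. Indeed, if $Y$ is a tangent vector of type $(0,1)$, then
$X=\iota^{-1}d\iota(Y)$ lies in $\mathfrak b$, and
\begin{equation}\label{e-dbar}
\bar\partial(S\circ\iota)(Y)=(\nabla_XS)\circ\iota .
\end{equation}

\section{From automorphic forms to $q$-series}\label{s-direct}
For $g\in U\diag(t_1,t_2,t_3)K$ with $t_i>0$, put $y_1=t_2/t_3$ and $y_2=t_1/t_2$.
We consider automorphic forms $\phi$ for which there is a number $0\leq\theta<w$
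with
\begin{equation}\label{e-growth}
\phi_v(\gamma g)\ll(y_1y_2)^\theta\qquad\text{for } y_1,y_2\geq\epsilon,
\end{equation}
for all $v\in V'$, $\gamma\in\SL(3,\Z)$ and $\epsilon>0$. Cusp forms satisfy this
with $\theta=0$.

\begin{proposition}\label{p-direct}
Let $\phi$ be an automorphic form of type $\pi$ for $\Gamma$ satisfying
\eqref{e-growth}. There is a system $F(\phi)$ for $\Gamma$ with the following
properties.
\begin{enumerate}
\item[(i)] Its coefficients are $C_\pi$ times the right-hand side of \eqref{e-AB},
where the constant $C_\pi$ does not depend on $\phi$ or $\Gamma$.
\item[(ii)] It obeys the three-term relation, and $[F(\phi)]=\phi$.
\item[(iii)] If $\phi$ is a cusp form, it has no poles.
\end{enumerate}
\end{proposition}

\noindent{\it Proof:}
We construct two canonical holomorphic sections $h^\pm_\ff$ of $\TT$ on each
$W_\ff$. Their difference will be $F_\ff$. After translating $\phi$ by
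$\SL(3,\Z)$ we may take $\ff=(a,\alpha)=\ff_0$ and use the coordinates
\eqref{e-coord}. Write $j=j_\ff$ and $\delta=w-\theta>0$.

\smallskip
{\em Step 1: two lifts of $W_\ff$ to $G$.}
On $G$ we have $|\xi_1x_3\kappa|=1$, so $\|j\|\asymp|\kappa|^w$. Let $R$ be the set
of points of $G$ over $W_\ff$ where $\eta a\leq|\xi a|$ and
$\alpha o\leq|\alpha x|$. It meets each fibre in the annulus
\begin{equation}\label{e-annulus}
\frac{\im\sigma}{|\kappa|^2}\leq|x_3|^3\leq\frac1{|\kappa|\im\tau},
\end{equation}
which is non-empty by \eqref{e-kappa}. By \eqref{e-norms}, on $R$ we have
$t_1^{-1}=|g^{-1}a|\asymp|\xi_1|$ and $t_3=|\alpha g|\asymp|x_3|$. Therefore
\begin{equation}\label{e-y}
y_1\gg\im\tau,\qquad y_2\gg\im\sigma,\qquad y_1y_2\asymp|\kappa|
\qquad\text{on }R .
\end{equation}

Let $\iota$ and $\iota^*$ be the sections of $G\to D$ defined by the equations
$\xi a=\eta a$ and $\alpha x=\alpha o$, respectively. Note that $\iota$ depends only
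on $a$, and $\iota^*$ only on $\alpha$. They lie on the two boundary circles of
\eqref{e-annulus}. Integrate \eqref{e-nabla} along a path in this annulus, and use
\eqref{e-growth} and \eqref{e-y}. For fixed $\tau,\sigma$ this gives
\begin{equation}\label{e-compare}
(S\circ\iota-S\circ\iota^*)/j\ll|\kappa|^{-\delta}\log(2+|\kappa|).
\end{equation}

The section $\iota$ is smooth on the larger set
\[
D_a=\{\eta a>0,\ \xi a\neq0\}
=\{(\tau,\sigma,\sigma'):\tau\in H,\ (\sigma,\sigma')\notin\R^2\}.
\]
It commutes with the group $P$ of upper triangular matrices in $G$ with positive
diagonal. This group contains the real translations and positive dilations of
$(\sigma,\sigma')$. Hence, for $\tau$ in a compact set, $\iota^{-1}d\iota$ is
bounded on the vector fields $\partial_{\bar\tau}$,
$|\kappa|\partial_{\bar\sigma}$ and $|\kappa|\partial_{\bar\sigma'}$. On the last
one it is bounded throughout $D_a$, because this field is $P$-invariant and $D_a$
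is the union of the $P$-translates of a compact set. Write
\[
\bar\partial(S\circ\iota)=j\,\omega,\qquad
\omega=\omega_1\,d\bar\tau+\omega_2\,d\bar\sigma+\omega_3\,d\bar\sigma' .
\]
The form $\omega$ is $\bar\partial$-closed and has period $N$ in $\sigma'$. By
\eqref{e-dbar}, \eqref{e-growth} and \eqref{e-y}, for $\tau$ in a compact set and
$\im\sigma\geq\epsilon$,
\begin{equation}\label{e-omega}
\omega_1,\omega_2\ll|\kappa|^{-\delta},\qquad
\omega_3\ll|\kappa|^{-1-\delta},\qquad
|\kappa|\asymp\im\sigma+|\im\sigma'| .
\end{equation}

\smallskip
{\em Step 2: the sections $h_\ff^\pm$.}
With $d^2\zeta$ denoting the area measure, set
\[
u^\pm(\tau,\sigma,\sigma')=\frac1N\int_{\C/N\Z}\omega_3(\tau,\sigma,\zeta)
\left(\cot\frac{\pi(\sigma'-\zeta)}N\mp i\right)d^2\zeta .
\]
Then $\partial_{\bar\sigma'}u^\pm=\omega_3$. In the range of \eqref{e-omega},
\begin{equation}\label{e-u}
u^\pm\ll(\im\sigma)^{-\delta},\qquad\text{and}\qquad
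u^\pm\to0\ \text{ as }\im z\to\pm\infty,
\end{equation}
the limit being locally uniform in $\tau,\sigma$.

Pair the distribution $\partial_{\bar\tau}u^\pm-\omega_1$ with a test function of
$\tau,\sigma$. Since $\omega$ is closed, the result is an entire function of
$\sigma'$. By \eqref{e-omega} and \eqref{e-u} it is bounded and tends to zero in one
direction, so it vanishes. The same holds for
$\partial_{\bar\sigma}u^\pm-\omega_2$. Hence $\bar\partial u^\pm=\omega$, and
\[
h^\pm_\ff=S\circ\iota-j\,u^\pm
\]
are holomorphic sections of $\TT$ on $W_\ff$.

By Liouville's theorem, $h_\ff^\pm$ is the only holomorphic section $h$ such that,
for fixed $\tau,\sigma$, the function $(S\circ\iota-h)/j$ is bounded in $z$ and
tends to zero as $\im z\to\pm\infty$. This property is unchanged by the stabilizer
of $\ff$. So the sections $h_\ff^\pm$ are well defined for all cusps, and they are
permuted by $\Gamma$.

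The same construction applies to $\iota^*$, with $(\sigma,\tau,z)$ in place of
$(\tau,\sigma,\sigma')$. By \eqref{e-compare} it gives the same sections
$h_\ff^\pm$. In particular, \eqref{e-u} holds for $(S\circ\iota^*-h^\pm_\ff)/j$
with $\tau$ and $\sigma$ exchanged. Define
\begin{equation}\label{e-F}
F_\ff=h_\ff^+-h_\ff^-=j\,\frac{2i}N\int_{\C/N\Z}\omega_3(\tau,\sigma,\zeta)\,d^2\zeta,
\qquad h_\ff=\tfrac12(h_\ff^++h_\ff^-).
\end{equation}
Then $F_\ff/j$ is a holomorphic function of $\tau,\sigma$ alone. It has period $N$
in each variable, and tends to zero when either imaginary part tends to infinity.
So $F_\ff/j=\sum_{m,n>0}B(m,n)e(m\tau+n\sigma)$.

\smallskip
{\em Step 3: the coefficients.}
For $y\in\R$, the number $2i\,\omega_3(i,i,iy)$ is a continuous linear function of
$\phi$, by \eqref{e-nabla} and \eqref{e-dbar}. Call this functional $v_y\in V'$.
Let $p_1\in\tilde D$ be the point with $\tau=\sigma=i$, $\sigma'=0$,
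$x_3=\xi_1=1$. The group $P$ commutes with $\iota$, and it maps the lines on which
$\tau,\sigma$ are constant to each other by positive dilations and translations of
$\sigma'$. Therefore \eqref{e-F} reads
\[
F_\ff(gp_1)=\int_\R\phi^\circ_{v_y}(g)\,dy,\qquad g\in P,
\]
where $\circ$ denotes the mean over left translations by the centre of $U$. Put
$g=u\,t_{m,n}^{-1}$ and take the Fourier coefficient of index $(m,n)$ in $u\in U$.
By \eqref{e-A},
\[
e^{-4\pi}\,B(m,n)\,(m^2n)^{-k/3}(mn^2)^{-l/3}
=\int_\R\frac{A(m,n)}{mn}\,\WW_{v_y}(1)\,dy .
\]
This proves (i). The $A(m,n)$ grow polynomially, by \eqref{e-A} and moderate
growth. So the $F_\ff$ form a system of $q$-series.

\smallskip
{\em Step 4: the cocycle.}
We claim that $h_\ff-h_\fg=\Psi(\ff,\fg)$ for $\ff<\fg$. Equivalently,
\begin{equation}\label{e-claim}
\Delta(\ff,\fg):=h_\ff^--h_\fg^+=\sum_{\fh\ \mathrm{between}\ \ff,\,\fg}F_\fh .
\end{equation}
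A rational plane cone can be subdivided into unimodular ones. So we may assume
that $\ff=\ff_0$, and that $\fg$ is $(e_1,e_2^*)$ or $(e_2,e_3^*)$.

Let $\fg=(e_1,e_2^*)$. Then $W_\ff\cap W_\fg=\{(\tau,\sigma,\sigma')\in H^3\}$. The
corresponding three coordinates for $\fg$ are $(-1/\tau,\sigma',-\sigma)$. The two
cusps have the same lift $\iota$, and $j_\fg/j$ depends only on $\tau$. Let
$\im\sigma\to\infty$. Then $(S\circ\iota-h_\ff^-)/j\to0$ by the first part of
\eqref{e-u}, and $(S\circ\iota-h_\fg^+)/j\to0$ by the second part. For
$\im\sigma'\to\infty$ the two parts exchange their roles. So $\Delta(\ff,\fg)/j$
tends to zero in both limits. It has period $N$ in $\sigma$ and $\sigma'$. Hence
its Fourier series contains only terms $e(n\sigma+n'\sigma')$ with $n,n'>0$.

If we identify the frequency $(n,n')$ with the row $(0,n',n)$, this says that the
frequencies of $\Delta(\ff,\fg)$ lie in the open cone spanned by the rows of $\ff$
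and $\fg$. The same then holds for every unimodular pair with column $e_1$. The
frequencies of $F_\fh$ lie on the ray spanned by the row of $\fh$. If this row is
the sum of the rows of $\ff$ and $\fg$, then by definition
\[
\Delta(\ff,\fg)=\Delta(\ff,\fh)+F_\fh+\Delta(\fh,\fg).
\]
Iterate this subdivision. By the Euclidean algorithm, every rational ray inside
the cone is reached after finitely many steps. So the part of the Fourier series
of $\Delta(\ff,\fg)$ on that ray is the corresponding $F_\fh$. This proves
\eqref{e-claim}.

If $\fg=(e_2,e_3^*)$, the coordinates $(\sigma,\tau,z)$ for $\fg$ are
$(-1/\sigma,-z,\tau)$. The same argument applies with the lift $\iota^*$ and the
Fourier series in $\tau$ and $-z$.

The claim shows that the sum of $\Psi$ along a closed path telescopes to zero, and
that $\Psi$ is the cocycle of the sections $h_\ff$. This proves (ii).

\smallskip
{\em Step 5: absence of poles.}
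Let $\phi$ be cuspidal. Take $\im\sigma=1$ and $\tau=\rho+i\epsilon$ with
$\rho\in\Q$, and put $\beta=(0,1,-\rho)$. At a point $g$ of the image of $\iota$ we
have $|x_3|^3=1/(|\kappa|\epsilon)\leq\epsilon^{-2}$. By \eqref{e-kappa},
\[
|\beta x|=|x_3|\epsilon,\qquad
|\beta o|=|\xi_1|^2\,|\im\sigma'-\rho|\leq\tfrac12|\xi_1|^2|\kappa|
=\tfrac12|x_3|\epsilon .
\]
So $|\beta g|\ll\epsilon^{1/3}$ by \eqref{e-norms}. Now \eqref{e-rapid} and the
uniform bound of Step 1 give $\omega_3\ll\epsilon^M|\kappa|^{-1-w}$ for every $M$.
By \eqref{e-F}, $F_\ff/j\ll\epsilon^{M-w}$. The same bound holds for each Fourier
coefficient in $\sigma$. The other variable is treated in the same way with
$\iota^*$.
\hfill$\square$

\section{From $q$-series to automorphic forms}\label{s-converse}
In this section $F$ is a system for $\Gamma$ that obeys the three-term relation.
Let $\TT$ be the torsor of $[F]$. It comes with sections $h_\ff$ such that
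$h_\ff-h_\fg=\Psi(\ff,\fg)$.

\begin{lemma}\label{l-moderate}
The class $[F]$ is an automorphic form of type $\pi$.
\end{lemma}

\noindent{\it Proof:}
We must prove moderate growth. The sets $W_\ff$ are inverse images of open subsets
of $S^2\times S^2$ under the map $p\mapsto(\eta/|\eta|,o/|o|)$. By the beginning of
Section \ref{s-cocycle}, these subsets cover $S^2\times S^2$. Choose a finite
subcover, with cusps $\ff_i$, and a subordinate smooth partition of unity $\rho_i$.
The class $[F]$ is represented by the form
$\varpi=\bar\partial(\sum\rho_ih_{\ff_i})$. On the support of $\rho_{i'}$,
\[
\varpi=\sum_i\Psi(\ff_i,\ff_{i'})\,\bar\partial\rho_i .
\]

Each point of $S^2\times S^2$ in the supports of $\rho_i$ and $\rho_{i'}$ has a
compact neighbourhood on which some fixed path from $\ff_i$ to $\ff_{i'}$ is
positive. Finitely many such neighbourhoods suffice. On their inverse images,
\eqref{e-bound} bounds $\Psi(\ff_i,\ff_{i'})$ by a polynomial in $|x|$, $|\xi|$,
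$|\eta|^{-1}$ and $|o|^{-1}$.

For $p$ in a compact subset of $\tilde D$, these four quantities at $gp$ are
bounded by a power of the matrix norm $|g|$. So are the derivatives of
$p\mapsto\rho_i(gp)$. Apply Cauchy's inequalities on balls whose radius is a fixed
negative power of $|g|$. We find that every $C^r$-seminorm of $g^{-1}\varpi$ on a
compact set is bounded by a power of $|g|$. Hence the same is true of
$v(g^{-1}[F])$ for each $v\in V'$.
\hfill$\square$

\begin{lemma}\label{l-injective}
If $[F]=0$, then $F=0$.
\end{lemma}

\noindent{\it Proof:}
The torsor has a global holomorphic section $h$. It is unique, hence
$\Gamma$-invariant. Put $E_\ff=(h_\ff-h)/j_\ff$, and consider the four cusps
$(e_1,\pm e_3^*)$, $(e_1,\pm e_2^*)$. Their domains are given by $\tau\in H$ and
$\pm\im\sigma>0$, respectively $\pm\im\sigma'>0$. The four functions $E_\ff$ have
period $N$ in $\sigma$ and $\sigma'$. On each of the four overlaps, the ratio of the
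factors $j_\ff$ depends only on $\tau$.

Let $n,n'>0$. The term $e(n\sigma+n'\sigma')$ occurs in only one of the four
differences $\Psi$, the one on the overlap $\im\sigma,\im\sigma'>0$. Let
$j_{\ff_0}f_{n,n'}(\tau)$ be its coefficient there. Going around the other three
overlaps, we see that $f_{n,n'}$ is the coefficient of the same term in
$E_{(e_1,-e_3^*)}$, multiplied by a holomorphic function of $\tau$ that does not
depend on $n,n'$. The Fourier series of $E_{(e_1,-e_3^*)}$ converges at
$\im\sigma=\im\sigma'=-M$ for every $M>0$. Therefore
\begin{equation}\label{e-super}
f_{n,n'}(\tau)\ll e^{-M(n+n')}\quad\text{for every }M,
\end{equation}
locally uniformly in $\tau$.

Let $B(m,n')$ be the coefficients of $F$ at the cusp $(e_1,e_2^*)$. Fix $n'$ and put
$\psi(\tau)=\sum_mB(m,n')e(-m/\tau)$. For $t\in N\Z_{>0}$, the cusp
$(e_1,e_2^*+te_3^*)$ is $\Gamma(N)$-equivalent to $(e_1,e_2^*)$. This gives
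\[
|f_{tn',n'}(\tau)|\asymp|\tau+t|^{-w}\,|\psi(\tau+t)| .
\]
By \eqref{e-super}, $\psi$ decays exponentially along the ray $i+\R_{>0}$. It has
polynomial growth on $\im\tau\geq1$. A non-zero holomorphic function of polynomial
growth on this half-plane satisfies
$\int_\R\log|\psi(i+t)|\,(1+t^2)^{-1}dt>-\infty$. Hence $\psi=0$, and
$F_{(e_1,e_2^*)}=0$. The argument applies to every $\SL(3,\Z)$-translate of $F$, so
$F=0$.
\hfill$\square$

\begin{lemma}\label{l-cuspidal}
If $F$ has no poles, then $[F]$ is a cusp form.
\end{lemma}

\noindent{\it Proof:}
Let $\mathcal S$ be the space of all systems, of all levels, that obey
\eqref{e-three} and have no poles. A matrix $\gamma\in\GL(3,\Q)$ of positive
determinant acts on $D$ and $\LL$ through $(\det\gamma)^{-1/3}\gamma\in G$. It acts
on cusps, viewed as pairs of rays. Such matrices are products of an element of
$\SL(3,\Z)$ and a rational upper triangular matrix with positive diagonal. The
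latter acts on $\tau$ and $\sigma$ by rational affine maps, and multiplies
$j_{\ff_0}$ by a constant. With Proposition \ref{p-paths}, this shows that $\gamma$
preserves $\mathcal S$. Clearly $[\gamma F]=\gamma[F]$.

Let $\A_f$ be the ring of finite adeles. Let $\mathbf S$ be the space of maps
$\mathbf F:\GL(3,\A_f)\to\mathcal S$ that are right invariant under an open
subgroup and satisfy $\mathbf F(\gamma g)=\gamma\mathbf F(g)$ for all these
$\gamma$. Every element of $\mathcal S$ is of the form $\mathbf F(1)$. By Lemmas
\ref{l-moderate} and \ref{l-injective}, the functions
$v(g_\infty^{-1}[\mathbf F(g)])$ embed $\mathbf S$ into the space of adelic
automorphic forms of type $\pi$ that are invariant under the positive real
scalars. The embedding commutes with $\GL(3,\A_f)$. Its image contains all cusp
forms, by Proposition \ref{p-direct}.

Suppose that the image is larger. Then it contains a non-zero form orthogonal to
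the cusp forms. At a fixed level the space of automorphic forms of type $\pi$ is
finite-dimensional. So there is such a form $\mathbf F$ that is unramified and is a
Hecke eigenform at all primes outside a finite set $\Sigma$. Let
$L^\Sigma(s)=\sum\lambda(n)n^{-s}$ be its standard $L$-function without the factors
at $\Sigma$. Since $\mathbf F$ is not cuspidal, by \cite{La},
\begin{equation}\label{e-isobaric}
L^\Sigma(s)=\prod_iL^\Sigma(s+s_i,\Pi_i).
\end{equation}
Here each $\Pi_i$ is a Dirichlet character ($n_i=1$) or a unitary cuspidal
representation of $\GL(2)$ ($n_i=2$), unramified outside $\Sigma$, and
$\sum n_i=3$. The central character has finite order, so $\sum n_i\re s_i=0$.

Let $B_g(m,n)$ be the coefficients of $\mathbf F(g)$ at $\ff_0$, and put
$\WW(g)=B_g(1,1)$. The equivariance of $\mathbf F$ under rational upper triangular
matrices shows that $\WW$ is a Whittaker function on $\GL(3,\A_f)$, for an
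unramified character, and that
\[
\WW(\diag(mn,m,1)g)=B_g(m,n)\,m^{-(2k+l)/3}n^{-(k+2l)/3}.
\]
In particular $\WW\neq0$. By Shintani's formula \cite{Shi}, $\WW$ is the product of
a function of the components in $\Sigma$ and of the normalized spherical Whittaker
functions at the other primes. Choose $g_\Sigma$, supported in $\Sigma$, with
$\WW(g_\Sigma)\neq0$.

Let $M$ be a sufficiently high power of the product of the primes in $\Sigma$. For
$n_0$ prime to $M$, let $g=\diag(n_0,1,1)_\Sigma^{-1}g_\Sigma$, where the subscript
denotes the components in $\Sigma$. Then
\[
B_g(1,n)=\WW(g_\Sigma)\,\lambda(n)\,n^{(k+2l)/3-1}
\qquad\text{for } n\equiv n_0 \bmod M .
\]
The part of $\sum_nB_g(1,n)e(n\sigma)$ on this progression is a linear combination
of rational translates of the whole series. So it is bounded as $\sigma\to0$ along
the imaginary axis. By the Mellin transform,
$\sum_{n\equiv n_0}\lambda(n)n^{-s}$ is holomorphic for $\re s>1-w$. As $w\geq1$,
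every twist of $L^\Sigma$ by a Dirichlet character unramified outside $\Sigma$ is
holomorphic for $\re s>0$. The coefficients $B_g(m,1)$ give the same conclusion for
the contragredient.

Passing to the contragredient if necessary, we may assume that in
\eqref{e-isobaric} the factor $\Pi_1$ is a Dirichlet character and
$\re s_1\leq\re s_i$ for all $i$. Then $\re s_1\leq0$. The twist of $L^\Sigma$ by
$\Pi_1^{-1}$ has a pole at $s=1-s_1$, because $L$-functions of unitary cuspidal
representations do not vanish for $\re s\geq1$ \cite{JS}. This is a contradiction.
\hfill$\square$
\medskip

\noindent{\it Proof of Theorem \ref{t-main}:}
By Proposition \ref{p-direct}, $\phi\mapsto F(\phi)$ maps cusp forms to systems
satisfying (ii), and $[F(\phi)]=\phi$. Conversely, let $F$ satisfy (ii). Then
$\phi=[F]$ is a cusp form by Lemmas \ref{l-moderate} and \ref{l-cuspidal}, and
$F=F(\phi)$ by Lemma \ref{l-injective}. So the two maps are inverse bijections. If
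the two spaces are non-zero, then $C_\pi\neq0$, and \eqref{e-AB} is the bijection
$\phi\mapsto C_\pi^{-1}F(\phi)$.
\hfill$\square$

\section{Elliptic $L$-values}\label{s-L}
The elliptic zeta value $Z_k$ recovers $\zeta(k)$ as the coefficient of a pole
\cite[Theorem 3.1]{FV2}. If we allow poles, the three-term relation has solutions
that play the same role for a classical cusp form. Let $f=\sum a(n)q^n$ be a cusp
form of weight $d$ for $\SL(2,\Z)$, and let $L(f,s)=\sum a(n)n^{-s}$. For an
arbitrary complex number $k$, put $l=d+1-k$ and define the {\em elliptic $L$-value}
\[
F_{f,k}(\tau,\sigma)=\sum_{m,n=1}^\infty a(mn)\,\Li_{1-k}(q^m)\,\Li_{1-l}(r^n),
\qquad \Li_{1-k}(q)=\sum_{n=1}^\infty n^{k-1}q^n .
\]
For comparison, $\sum_m\Li_{1-k}(q^m)=\sum_n\sigma_{k-1}(n)q^n$. The definitions of
a system and of the three-term relation make sense for these weights.

\begin{thm}\label{t-L}
Let $k\in\C$.
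\begin{enumerate}
\item[(i)] The series $F_{f,k}$ obeys the three-term relation of weight $(k,l)$ for
$\SL(3,\Z)$.
\item[(ii)] As $\tau\to0$ along the imaginary axis,
\[
\lim_{\tau\to0}\ \lim_{\sigma\to i\infty}(-2\pi i\tau)^k\,r^{-1}F_{f,k}(\tau,\sigma)
=\Gamma(k)L(f,k).
\]
\end{enumerate}
\end{thm}

In particular, the condition on poles cannot be omitted from Theorem \ref{t-main}.
\medskip

\noindent{\it Proof:}
We may assume that $f$ is a normalized Hecke eigenform. Let $\Pi_f$ be its unitary
automorphic representation. The bound \eqref{e-bound} is locally uniform in $k$, so
the left-hand side of \eqref{e-three} is an entire function of $k$. It thus
suffices to prove (i) for $\re k=w$.

Let $\phi$ be the Eisenstein series of level one induced from
$\Pi_f|\det|^{(l-k)/6}\otimes|\cdot|^{(k-l)/3}$. The inducing representation is
unitary. Hence $\phi$ is defined and non-zero, and its constant terms along the two
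maximal parabolic subgroups are cuspidal with unitary exponents
\cite[II.1.7, IV.3.12]{MW}. It is of type $\pi_{k,l}$. Approximation by constant
terms \cite[I.2]{MW} gives \eqref{e-growth} with $\theta=1<w$. By Proposition
\ref{p-direct}, $F(\phi)$ is a non-zero solution of \eqref{e-three}.

By \cite{Shi}, the coefficients $A(m,n)$ of $\phi$ are multiplicative up to a
constant factor, and $A(p^\mu,p^\nu)$ is the Schur polynomial of the partition
$(\mu+\nu,\mu,0)$ in the Satake parameters. These parameters are
$p^{(k-l)/6}\alpha_p^{\pm1}$ and $p^{(l-k)/3}$, where $\alpha_p^{\pm1}$ are those of
$\Pi_f$. The branching rule from $\GL(3)$ to $\GL(2)\times\GL(1)$ turns
\eqref{e-AB} into
\[
B(m,n)=\sum_{m_1\mid m,\ n_1\mid n}m_1^{k-1}n_1^{l-1}\,
a\!\left(\frac{mn}{m_1n_1}\right).
\]
These are the coefficients of $F_{f,k}$, which proves (i).

For (ii), the inner limit of $r^{-1}F_{f,k}$ is
\[
\sum_mB(m,1)q^m=\frac1{2\pi i}\int_{\re s\gg0}
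\Gamma(s)L(f,s)\,\zeta(s-k+1)\,(-2\pi i\tau)^{-s}\,ds .
\]
The function $\Gamma(s)L(f,s)$ is entire, so the only pole of the integrand is at
$s=k$. Moving the contour to the left gives the claim.
\hfill$\square$

\end{document}
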